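\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\def\FM{{\mathbb F}} \def\NM{{\mathbb N}} \def\QM{{\mathbb Q}}
\def\ZM{{\mathbb Z}} \def\CM{{\mathbb C}} \def\WM{{\mathbb W}}
\def\AC{{\mathcal A}} \def\BC{{\mathcal B}} \def\EC{{\mathcal E}}
\def\OC{{\mathcal O}} \def\SC{{\mathcal S}} \def\XC{{\mathcal X}}
\def\ZC{{\mathcal Z}}
\def\Gb{{\mathbf G}} \def\hG{{\mathfrak h}} \def\mG{{\mathfrak m}}
\def\g{\gamma} \def\G{\Gamma} \def\e{\varepsilon}
\def\la{\lambda} \def\La{\Lambda} \def\Sti{{\tilde S}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
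\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\rk}{rk}
\def\GL{{\mathrm{GL}}} \def\GU{{\mathrm{GU}}} \def\Sp{{\mathrm{Sp}}}
\def\SO{{\mathrm{SO}}} \def\Or{{\mathrm{O}}}
\def\CSp{{\mathrm{CSp}}} \def\CSO{{\mathrm{CSO}}}

\begin{document}

\baselineskip=16pt

\title[Unipotent blocks of classical groups]{On the dependence on $q$ of the unipotent blocks of finite classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\ell$ be any prime. We prove that the unipotent $\ell$-blocks of a general linear, unitary or adjoint classical group over $\FM_q$ depend, up to Morita equivalence, only on the closed subgroup of $\ZM_\ell^\times$ generated by $q$. There is no condition on the rank or on the defect groups. The main step shows that, for suitable field automorphisms, the Glauberman correspondence comes from a splendid Morita equivalence.
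\end{abstract}

\maketitle

Let $\Gb$ be a connected reductive group, given by a root datum and a diagram automorphism, so that there is a finite group $\Gb(q)$ for each prime power $q$. Let $\ell$ be a prime not dividing $q$, and let $\OC$ be a complete discrete valuation ring of characteristic $0$ whose residue field $k$ is algebraically closed of characteristic $\ell$. We write $\BC(\Gb(q))$ for the sum of the unipotent blocks of $\OC\Gb(q)$.

Bonnaf\'e and Kessar \cite{BK} asked how much of this algebra depends on $q$. They examined one projective module, the unipotent part of a Gelfand-Graev module. For $\ell$ prime to the order of the Weyl group, they showed that its endomorphism algebra is the same for $q$ and $q^m$ whenever $\ell$ is prime to $[\Gb(q^m):\Gb(q)]$. Li and Shotton \cite{LS} later computed this endomorphism algebra for all good $\ell$. The statement one would like to have concerns all modules at once (see the discussion in \cite[\S 6.1]{Ro}).

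\bigskip

\begin{quotation}
\noindent{\bf Conjecture.}
{\it If $q$ and $q'$ generate the same closed subgroup of $\ZM_\ell^\times$, then $\BC(\Gb(q))$ and $\BC(\Gb(q'))$ are Morita equivalent.}
\end{quotation}

\bigskip

For odd $\ell$, the hypothesis says that $q$ and $q'$ have the same order $d$ modulo $\ell$, and that $q^d-1$ and $q'^d-1$ have the same $\ell$-part. For $\ell=2$, it says that $q\equiv q' \bmod 4$, and that $q^2-1$ and $q'^2-1$ have the same $2$-part.

Under this hypothesis the two groups have equivalent fusion systems and $\ell$-completed classifying spaces, by Broto, M\o ller and Oliver \cite{BMO}. This controls the thick subcategory generated by the trivial module. Perfect isometries between blocks for different values of $q$ were obtained by Watanabe \cite{Wa} and Kessar \cite{Ke}. Morita equivalences were obtained by Puig \cite{Pu} for principal blocks when $\ell$ divides $q-1$ and is prime to the order of the Weyl group, and for several groups of small rank (see for instance \cite{Ku}, \cite{KK}). The analogue for Hecke algebras of type $A$ over $k$ is due to Brundan and Kleshchev \cite{BrKl}. The closest general result is a recent theorem of Eteve \cite{Et3}: for groups with connected centre, the Morita class of $k\otimes\BC(\Gb(q))$ is a locally constant function of $q\in\ZM_\ell^\times$. This compares $q$ only with those $q'$ which are congruent to it modulo a high power of $\ell$.

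We prove the conjecture for classical groups, for every prime $\ell$.

\bigskip

\noindent{\bf Theorem A.}
{\it Let $\Gb$ be $\GL_m$, $\GU_m$, or an adjoint group of type $A$, ${}^2\!A$, $B$, $C$, $D$ or ${}^2\!D$. If $q$ and $q'$ generate the same closed subgroup of $\ZM_\ell^\times$, then $\BC(\Gb(q))$ and $\BC(\Gb(q'))$ are Morita equivalent $\OC$-algebras.}

\bigskip

In particular the unipotent blocks of the two groups have the same decomposition matrices, up to the order of rows and columns. The numbers $q$ and $q'$ may be powers of different primes, and they may be even. In types $B$, $C$, $D$ and ${}^2\!D$, the isogeny type is irrelevant if $\ell$ is odd.

Theorem A is obtained by combining Eteve's work with the following more precise result, whose proof does not use that work. We call a Morita equivalence {\it splendid} if it is induced by an $\ell$-permutation bimodule.

\bigskip

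\noindent{\bf Theorem B.}
{\it Let $\Gb$ be one of $\GL_{n/2}$, $\GU_{n/2}$, $\Sp_n$, $\Or_n^\pm$, $\SO_n^\pm$, with $n$ even. If $\ell=2$, allow also $\CSp_n$, $\CSO^\pm_n$, and $\SO_n$ with $n$ odd. Let $q$ be a power of an odd prime $p\neq\ell$, with $p>3n$ if $\ell=2$. Let $u$ be a prime not dividing $p\ell(\ell-1)$ such that the order of $q$ modulo $u$ is odd and larger than $n$. Then $\BC(\Gb(q^u))$ and $\BC(\Gb(q))$ are splendidly Morita equivalent.}

\bigskip

\noindent{\sc Remark - } The condition on the index used in \cite{BK} is too weak for a Morita equivalence. If $\ell>3$ divides $q+1$, it holds for $\mathrm{PGL}_2(q)\subset\mathrm{PGL}_2(q^2)$. But the exceptional vertex is at an end of the Brauer tree for the first group, and in the middle for the second. We do not treat groups of exceptional type, and we do not claim that the equivalences of Theorem A are splendid.

\bigskip

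Here is the idea of the proof. A field automorphism of order $u$ acts coprimely on $\Gb(q^u)$. Its trace on the restriction functor is a virtual bimodule $\g$ which lifts the Glauberman correspondence, and the problem is to show that $\g$ is a true bimodule. We reduce this to finding modules which are unitriangular with respect to the simple modules and which $\g$ sends to true modules. For $\GL_m$, permutation modules on flags have this property. In general we use iterated Howe lifts.

The reduction is inspired by Linckelmann's study of stable equivalences \cite{Li}, and by the method of removing known composition factors from permutation modules, as in \cite{Ku} and \cite{KK}. The chains of dual pairs which we use go back to Kraft and Procesi \cite{KP}. The largest constituent of a Howe lift was studied by Gurevich and Howe \cite{GH}, and Proposition \ref{whittaker} is a finite analogue of a theorem of Gomez and Zhu \cite{GZ}.

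Section 1 collects the known results that we need. Section 2 constructs $\g$, and Section 3 gives a criterion for it to be a Morita bimodule; these two sections concern arbitrary finite groups. In Section 4 we check the criterion for classical groups. Theorems A and B are deduced in Section 5.

\bigskip

\noindent{\sc Notation - } The letter $\La$ stands for $\OC$ or $k$. All modules are finitely generated and $\La$-free. For a finite group $G$, let $\AC(\La G)$ be the complex vector space having as a basis the isomorphism classes of indecomposable $\La G$-modules. Thus $[M]=[M']$ in $\AC(\La G)$ if and only if $M\simeq M'$. An element of the form $[M]$ is called {\it effective}. We identify the roots of unity of order prime to $\ell$ in $\OC$, $k$ and $\CM$.

The projective cover of $S$ is denoted by $P(S)$, the Brauer homomorphism by $\Br_Q$, and the Brauer quotient of $M$ by $M(Q)$. We use freely the theory of $\ell$-permutation modules \cite{Br1}. They lift uniquely from $k$ to $\OC$, so in proving Theorem B we may assume that $\OC$ contains enough roots of unity. A prime, as in $G'$, never denotes a derived subgroup.

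\section{Background material}

\subsection{The set-up}\label{setup}
Let $n$, $q$ and $u$ satisfy the hypotheses of Theorem B. Let $V$ be an $n$-dimensional $\FM_q$-space with a non-degenerate symmetric or alternating form; if $\ell$ is odd, we assume that $n$ is even. Let $E\subset\End(V)$ be either $\FM_q$, or a quadratic \'etale $\FM_q$-algebra on which adjunction induces the non-trivial automorphism. The group $I(V)$ of $E$-linear isometries is symplectic or orthogonal in the first case. It is $\GL_{n/2}(q)$ or $\GU_{n/2}(q)$ in the second.

If $\ell=2$ and $E=\FM_q$, let $G'$ be the group of similitudes of $V$ whose multiplier is a $2$-element. In all other cases let $G'=I(V)$. Let $G$ be the group defined in the same way from $V\otimes\FM_{q^u}$. The group $C=\mathrm{Gal}(\FM_{q^u}/\FM_q)$ acts on $G$ with fixed points $G'$. Our hypotheses imply that $u$ is odd, that $u>n$, and that
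\begin{equation}\label{orders}
u\nmid |\GL_m(q^u)|\quad\text{and}\quad \ell\nmid[\GL_m(q^u):\GL_m(q)]\qquad\text{for all } m\le n.
\end{equation}
Let $b$ be the sum of the unipotent block idempotents of $G$. (A character of an orthogonal group is unipotent if it lies over a unipotent character of the special orthogonal group.) Each of these blocks is $C$-stable, since $C$ fixes the unipotent characters. If $\ell=2$, then $b$ is the principal block \cite[Chapter 21]{CE}.

\subsection{Weil representations}\label{weil}
Let $\WM$ be a symplectic space over a finite field of odd characteristic $p$. Once a central character has been chosen, $\Sp(\WM)$ acts on the irreducible $\OC$-lattice of the Heisenberg group. We denote this {\it Weil lattice}, and also its character, by $\omega_\WM$. We need the following properties \cite{Ger}, \cite{Th}.

\begin{itemize}
\item[(W1)] It takes orthogonal sums to tensor products, and it is compatible with restriction of scalars.
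\item[(W2)] If $\WM=L\oplus L^*$, then its restriction to $\GL(L)$ is the permutation module $\OC L$ twisted by the Legendre symbol of the determinant.
\item[(W3)] If $g-1$ is invertible, then $\omega_\WM(g)$ depends only on $\det(g-1)$.
\item[(W4)] There is a non-trivial additive character $\psi$, independent of $\WM$, such that
$$\omega_\WM(\exp Z)=|\WM|^{-1/2}\sum_{x\in\WM}\psi((x,Zx))$$
for all $Z\in\mathfrak{sp}(\WM)$ with $Z^{p-1}=0$.
\end{itemize}
The last two are special cases of the character formula of \cite{Th}. For (W4), note that $\exp Z-1$ is the product of $Z$ by a unipotent polynomial in $Z$.

If $(H_0,H_1)$ is a dual pair in $\Sp(\WM)$, if $\e$ is a linear character of $H_0\times H_1$ and if $\rho$ is a character of $H_1$, the {\it Howe lift} of $\rho$ is the character
$$\Theta(\rho):g\longmapsto \frac{1}{|H_1|}\sum_{h\in H_1}(\e\,\omega_\WM)(g,h)\rho(h).$$
A linear or unitary dual pair lies in a linear or unitary subgroup of $\Sp(\WM)$ of maximal rank. We denote by $\nu$ the linear character of order $2$ of that subgroup.

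\subsection{Unipotent blocks for odd $\ell$}\label{odd facts}
Let $H_0$ be a linear, unitary, symplectic or even orthogonal group, in odd characteristic. The {\it entries} of a unipotent character are the parts of its partition in the first two cases, the trivial character having a single non-zero part. In the other cases they are the entries of both rows of its symbol. After adding zero parts or shifting symbols, all unipotent characters of $H_0$ have the same large number $r$ of entries. Write them as $z_1(\chi)\le\dots\le z_r(\chi)$. Their sum does not depend on $\chi$.

Write $\varphi\prec\chi$ if $\sum_{i\le j}z_i(\varphi)\le\sum_{i\le j}z_i(\chi)$ for all $j$, with at least one strict inequality. This is the usual order on families, that is, the closure order on wave front sets (see \cite{GI}). So, if $h(\chi)$ denotes the dimension of the wave front set of $\chi$,
\begin{equation}\label{monotone}
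\varphi\prec\chi\quad\Longrightarrow\quad h(\varphi)<h(\chi).
\end{equation}

\begin{theo}[\cite{Di}, \cite{Ge}, \cite{BDT}]\label{unitriangular}
Let $\ell$ be odd. The simple modules in the unipotent blocks of $kH_0$ can be labelled $S_\chi$ by the unipotent characters, in such a way that the reduction of $\chi$ contains $S_\chi$ once, and otherwise only factors $S_\varphi$ with $h(\varphi)<h(\chi)$.
\end{theo}

The orthogonal case follows from the special orthogonal case by Clifford theory.

\begin{theo}[\cite{AMR}, \cite{Pa1}]\label{howe}
Let $\chi$ be a unipotent character of $H_0$. There are a dual pair $(H_0,H_1)$, a linear character $\e$ and a unipotent character $\chi^\flat$ of $H_1$, with entries $z_1(\chi),\dots,z_{r-1}(\chi)$, such that:
\begin{itemize}
\item[(a)] if $\rho$ is a unipotent character of $H_1$, then every constituent $\varphi$ of $\Theta(\rho)$ is unipotent and satisfies $z_j(\varphi)\le z_j(\rho)$ for $j<r$;
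\item[(b)] $\chi$ occurs once in $\Theta(\chi^\flat)$, and no other constituent has the same entries.
\end{itemize}
For linear and unitary groups, $\e=\nu$. Otherwise one member of the pair is even orthogonal, and $\e$ is a power of its determinant. The natural module of $H_1$ is not larger than that of $H_0$. These choices depend only on the label of $\chi$ and on the order of the field modulo $4$.
\end{theo}

This is read off from the explicit form of the correspondence. In a constituent of $\Theta(\rho)$, one row of the symbol has one entry more than the matching row of $\rho$, and it interlaces that row. The other row is termwise at most the other row of $\rho$. Either row can be made the longer one, by choosing the Witt type of $H_1$ if $H_0$ is symplectic, or $\e$ if $H_0$ is orthogonal. One chooses a row containing $z_r(\chi)$. For partitions, the relevant condition is that the $(i+1)$-th part of $\varphi$ is at most the $i$-th part of $\rho$.

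\subsection{Unipotent blocks for $\ell=2$}\label{even facts}
Let $\ell=2$, and let $H_0$ be a linear, unitary, symplectic or orthogonal group in odd characteristic.

\begin{itemize}
\item[(E1)] The irreducible Brauer characters in the principal block of $H_0$ remain linearly independent on restriction to unipotent elements \cite{GM}, \cite{Ch}. So there are at most as many of them as there are unipotent classes.
\item[(E2)] For $\e=1$, Howe lifts of characters of the principal block lie in the principal block.
\end{itemize}
In (E1), the orthogonal case follows from the special orthogonal one, as the irreducible Brauer characters restrict to orbit sums. As for (E2), the principal block is the union of the Lusztig series of $2$-elements \cite[Chapter 21]{CE}, and the Howe correspondence preserves the semisimple label up to sign and up to eigenvalues $\pm1$ \cite{AMR}, \cite{Pa2}.

\section{The Glauberman bimodule}

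In this section and the next, $G$ is any finite group acted on by a group $C=\langle c\rangle$ of odd prime order $u$. If $H$ is a $C$-stable subgroup, we write $H'=H^C$. We assume that the action is {\it admissible}, by which we mean that
$$u\nmid\ell|G|\qquad\text{and}\qquad\ell\nmid[G:G'].$$
We use the standard facts on coprime action \cite[Chapter 13]{Is}. The action on any $C$-stable subgroup is admissible. Subgroups of $G'$ which are conjugate in $G$ are conjugate in $G'$, and $N_G(Q)=C_G(Q)N_{G'}(Q)$ for $Q\le G'$. The $C$-stable conjugacy classes of $G$ correspond bijectively to the classes of $G'$, and $C$ has only one fixed point on $G/G'$.

\subsection{The automorphism $c$ is inner on stable blocks}
A $C$-stable character $\chi\in\Irr G$ has a unique extension $\tilde\chi$ to $G\rtimes C$ whose determinant is trivial on $C$. The Glauberman correspondence $\chi\mapsto\chi'$ is the bijection onto $\Irr G'$ defined by
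\begin{equation}\label{glauberman}
\tilde\chi(c^ig)=\e_\chi\chi'(g)\qquad(g\in G',\ u\nmid i),
\end{equation}
where $\e_\chi=\pm1$. By Watanabe's theorem \cite{Wa}, all characters of a $C$-stable block $f$ are $C$-stable, and $\chi\mapsto\e_\chi\chi'$ is a perfect isometry between $f$ and a block $f'$ of $G'$. In particular it preserves defects. Let $A$ be the sum of the $C$-stable block algebras of $\OC G$.

\begin{lem}\label{inner}
There is a unique $s_G\in A^\times$ which acts on each irreducible representation $\chi$ of $A$ as $c$ acts in $\tilde\chi$. It satisfies $s_G^u=1$ and induces $c$ by conjugation. If $Q$ is an $\ell$-subgroup of $G'$, then $\Br_Q(s_G)=s_{C_G(Q)}\Br_Q(1_A)$.
\end{lem}

\begin{proof}
The existence is essentially in \cite{Wa}; we recall the argument. Let $f$ be a $C$-stable block, with defect group $D\le G'$. It has a $C$-stable canonical character of $DC_G(D)$. The $u$ extensions of this character to $DC_G(D)C$ have distinct determinants at $c$, so they are not conjugate under $N_{GC}(D)$. By Brauer's first main theorem, $f$ is covered by $u$ blocks of $G\rtimes C$. These are permuted regularly by $\Irr C$.

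The Galois group of $\QM(\zeta_{u|G|})$ over $\QM(\zeta_{|G|})$ fixes all the $\tilde\chi$, and it fixes only one element of $\Irr C$. So it fixes only one of these blocks, say $\tilde f$, and $\tilde f$ contains all the $\tilde\chi$. Multiplication by $\tilde f$ is an isomorphism $\OC Gf\to\OC[G\rtimes C]\tilde f$, and we let $s_Gf$ be the preimage of $c\tilde f$.

Let $t:\OC G\to\OC G'$ be the truncation map. By (\ref{glauberman}), for $u\nmid i$,
$$t(s_G^if)=\sum_{\chi\in\Irr f}\e_\chi\frac{\chi(1)|G'|}{\chi'(1)|G|}\,e_{\chi'},$$
where $e_{\chi'}$ is the central idempotent of $\chi'$. This is a unit of $\OC G'f'$, and it does not depend on $i$.

Put $H=C_G(Q)$. The element $\Br_Q(s_G)$ induces $c$ on $kH\Br_Q(1_A)$. So the blocks $f$ of that algebra are $C$-stable, and $\Br_Q(s_G)=\sum_f\la_fs_Hf$ with $\la_f^u=1$. As $\Br_Q$ commutes with truncation, $\sum_f\la_f^i\,t(s_Hf)$ is the same for $i=1$ and $i=2$. Hence $\la_f=1$.
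\end{proof}

\subsection{Traces of $c$}
Write $s=s_G=\sum_\la\la e_\la$, where $\la$ runs over the $u$-th roots of unity and the $e_\la$ are orthogonal idempotents. They commute with $G'$. The {\it Glauberman bimodule} and its dual are
$$\g=\sum_\la\la\,[e_\la A]\qquad\text{and}\qquad\g^*=\sum_\la\la^{-1}[Ae_\la].$$
They are complex linear combinations of $(\OC G',A)$-bimodules and of $(A,\OC G')$-bimodules respectively. The constituents of $\g$ are summands of $\OC G$. So they are $\ell$-permutation modules, projective on both sides, with diagonal vertices $\delta Q$ where $Q\le G'$. On characters, $\g$ sends $\chi$ to $\e_\chi\chi'$. We denote tensor products by juxtaposition.

For a $\La[G\rtimes C]$-module $M$, put
$$\tau(M)=\sum_\la\la\,[\ker(c-\la)]\in\AC(\La G')\qquad\text{and}\qquad
\hat\tau(M)=\sum_\la\la\,[M^\la]\in\AC(\La G),$$
where $M^\la$ is the $\la$-eigenspace of the central element $cs^{-1}$ on $1_AM$.

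Note that $\tau(M)=0$ if the restriction of $M$ to $G'\times C$ is induced from $G'$. A subgroup of $G'\times C$ either contains $C$ or lies in $G'$. So, for any finite $(G'\times C)$-set $X$,
\begin{equation}\label{permutation}
\tau(\La X)=[\La X^C].
\end{equation}
The map $\tau$ is multiplicative for tensor products, and it commutes with reduction from $\OC$ to $k$.

\begin{prop}\label{inverse}
We have $\g\g^*=[\OC G']$ and $\g^*\g=[A]$. Moreover $\tau=\g\hat\tau$ and $\hat\tau=\g^*\tau$. The same holds if $s_G$ is replaced by any $s\in A^\times$ which induces $c$ and satisfies $s^u=1$.
\end{prop}

\begin{proof}
The module $(1-1_A)M$ is induced from $G$, because $C$ permutes the non-stable blocks freely. This gives $\tau=\g\hat\tau$.

Next, $c$ acts on $e_\la Ae_\mu$ by the scalar $\la\mu^{-1}$. So $\g\g^*=\tau(A)=\tau(\OC G)$, where $\tau$ is taken for the group $G\times G$. By (\ref{permutation}), this is $[\OC G']$.

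Therefore $X\mapsto\g X\g^*$ maps the span of the $\ell$-permutation $(A,A)$-bimodules onto the span of the $\ell$-permutation $\OC[G'\times G']$-modules. We claim that it is injective. Put $\G=G\times G$. Since $c$ is inner on $A$, all $(A,A)$-bimodules are $C$-stable. The $C$-stable indecomposable $\ell$-permutation $\OC\G$-modules correspond to the pairs $(Q,S)$, where $Q$ is an $\ell$-subgroup of $\G'$ up to conjugacy and $S$ is a $C$-stable simple $kN_\G(Q)$-module. By Brauer's permutation lemma, the number of such $S$ is the number of $C$-stable $\ell$-regular classes of $N_\G(Q)$. This is the number of simple $kN_{\G'}(Q)$-modules. So the dimension of the source is at most that of the target, which proves the claim.

Now $[A]$ and $\g^*\g$ have the same image, so they are equal. Finally $\g^*\tau=\g^*\g\hat\tau=\hat\tau$.
\end{proof}

\begin{coro}\label{invariants}
Let $H$ be a $C$-stable normal subgroup of $G$ and let $M$ be an $\OC[G\rtimes C]$-module. If $\tau(M)=[M']$, then $\tau(M^H)=[(M')^{H'}]$.
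\end{coro}

\begin{proof}
We may assume that $G=HG'$. For an $\OC[G\rtimes C]$-module $Y$, put $\Phi(Y)=\tau((M\otimes Y)^H)$. This vanishes if $Y$ is induced from $G$. It is multiplied by $\la$ when the action of $c$ on $Y$ is multiplied by $\la$. So $\Phi(Y)$ depends only on $\hat\tau(Y)$. By Proposition \ref{inverse}, it depends only on $\tau(Y)$.

By (\ref{permutation}), we get $\Phi(\OC)=\Phi(\OC[G/G'])$. It remains to note that $(M\otimes\OC[G/G'])^H\simeq M^{H'}$ as $\OC[G'\times C]$-modules.
\end{proof}

\section{A criterion for Morita equivalence}

The element $\g$ need not be effective. For instance, let $G=\mathrm{Sz}(8)$, $u=3$ and $\ell=5$. The action of the field automorphism is admissible, but $\e_\chi=-1$ for the characters of degree $14$.

\subsection{Triangular systems}
Let $b$ be a sum of $C$-stable block idempotents of $\OC G$, and let $Q$ be an $\ell$-subgroup of $G'$. Put $H=C_G(Q)$ and $N=N_G(Q)=HN'$.

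\begin{defi}\label{system}
A {\it triangular system} for $(b,Q)$ consists of the following data:
\begin{itemize}
\item a finite $N'$-set $\XC$, with an invariant function $h$ to a totally ordered set;
\item an equivariant bijection $x\mapsto S_x$ onto the set of simple $kH\Br_Q(b)$-modules, and an equivariant injection $x\mapsto S'_x$ into the set of simple $kH'$-modules;
\item for each $x$, with stabilizer $N'_x$ and with $N_x=HN'_x$, a $k[(N_x/Q)\rtimes C]$-module $T_x$ and a $k[N'_x/Q]$-module $T'_x$.
\end{itemize}
We require that:
\begin{itemize}
\item[(T1)] $\tau(T_x)=[T'_x]$;
\item[(T2)] as a $kH$-module, $T_x$ has the composition factor $S_x$ once, and its other factors are of the form $S_y$ with $h(y)<h(x)$; the same holds for $T'_x$ and the $S'_y$.
\end{itemize}
\end{defi}

\begin{theo}\label{criterion}
Assume that $(b,Q)$ has a triangular system for every $\ell$-subgroup $Q$ of $G'$. Then $\g b$ is effective. The corresponding bimodule induces a splendid Morita equivalence between $\OC Gb$ and $\OC G'b'$. It sends $S_x$ to $S'_x$ for the system attached to $Q=1$.
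\end{theo}

The rest of this section proves this theorem.

\subsection{Projective summands}
Fix $Q$ and a triangular system. Let
$$\Delta=N_{G'\times G}(\delta Q)/\delta Q=\{(n',n)\in N'\times N\mid n'n^{-1}\in H\}/\delta Q,$$
and let $\Delta_x$ be the subgroup where $n'\in N'_x$. Both $1\times H$ and $H'\times1$ embed in $\Delta_x$ as normal subgroups. The quotients are $N'_x/Q$ and $N_x/Q$ respectively.

Let $M$ be a $k\Delta$-module. If $X$ is a $k[N_x/Q]$-module, then $MX=M\otimes_{kH}X$ is a $k[N'_x/Q]$-module, for the diagonal action of $\Delta_x$. In the same way, $M^*X'=M^*\otimes_{kH'}X'$ is a $k[N_x/Q]$-module if $X'$ is a $k[N'_x/Q]$-module.

By (T2), $T_x$ has a unique composition factor $\Sti_x$ over $N_x$ which extends $S_x$. Define $\Sti'_x$ in the same way. Say that a simple $k\Delta$-module $L$ is {\it in column $x$} if its restriction to $1\times H$ contains $S_x^*$, and {\it in row $x$} if its restriction to $H'\times1$ contains $S'_x$. Thus $P(L)S_x\neq0$ if and only if $L$ is in column $x$.

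By Clifford theory, the simple modules in column $x$ are the
$$L(U)=\Ind_{\Delta_x}^\Delta(U\otimes\Sti_x^*),$$
where $U$ runs over the simple $k[N'_x/Q]$-modules. They are pairwise non-isomorphic.

\begin{lem}\label{summands}
Let $M$ be a $k\Delta$-module which is projective over $1\times H$. The multiplicity of $P(U)$ as a summand of $M\Sti_x$ equals that of $P(L(U))$ as a summand of $M$. In particular $P(L(U))\Sti_x\simeq P(U)$.
\end{lem}

\begin{proof}
The multiplicity of $P(L)$ in $M$ is the dimension of the space of maps $M\to L$ which factor through a projective module. By adjunction, for $L=L(U)$, this is the dimension of the image of the relative trace $\Tr_1^{\Delta_x}$ on $\Hom_k(M,U\otimes\Sti_x^*)$.

Since $M$ is projective over $1\times H$, the image of $\Tr_1^{1\times H}$ is the whole of
$$\Hom_{1\times H}(M,U\otimes\Sti_x^*)=\Hom_k(M\Sti_x,U).$$
The first assertion follows by transitivity of relative traces. The second follows because $P(L(U))\Sti_x$ is projective.
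\end{proof}

The lemma also holds with the two sides exchanged.

\subsection{Removing composition factors}
The Brauer quotient of $\g b$ at $\delta Q$ is
$$\g_Q=\sum_\la\la\,[\Br_Q(e_\la b)\,kH]\in\AC(k\Delta).$$
The element $\Br_Q(s_Gb)$ induces $c$ on $kN_x\Br_Q(b)$. We use it to decompose $T_x=\bigoplus_\la T_x^\la$. Then (T1) and Proposition \ref{inverse}, applied to $N_x$, give
\begin{equation}\label{test}
\sum_\la\la\,\g_Q[T_x^\la]=[T'_x]\qquad\text{and}\qquad\g_Q^*[T'_x]=\sum_\la\la\,[T_x^\la].
\end{equation}

The factor $\Sti_x$ occurs in exactly one $T_x^\la$, and in fact $\la=1$. Indeed, by Lemma \ref{inner}, $\g_Q^*$ acts on the characters of $H'$ by the Glauberman correspondence, up to signs. So the second equation, restricted to $H$, shows that $\la$ is an integer.

\begin{prop}\label{stripping}
Assume that
$$\g_Q=[M]+\sum_Ln_L[P(L)],$$
where $M$ is a $k\Delta$-module without projective summands and $n_L\in\CM$. Then, for all $x\in\XC$:
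\begin{itemize}
\item[(a)] $n_L\in\NM$ for every $L$ in column $x$ or in row $x$;
\item[(b)] $\g_Q[S_x]=[S'_x]$ in $\AC(kH')$, and $\g_Q^*[S'_x]=[S_x]$ in $\AC(kH)$.
\end{itemize}
In particular $\g_Q$ is effective.
\end{prop}

\begin{proof}
All constituents of $\g_Q$ are summands of $kH$, so they are projective on both sides. We argue by induction on $h(x)$. Call $y$ {\it low} if $h(y)<h(x)$. Call a module low if its restriction to $H$, or to $H'$, has only composition factors with low labels.

By (a) and (b) for low labels, a module $L$ with $n_L\neq0$ is in a low column if and only if it is in a low row. Let $M^+$ be the direct sum of $M$ and of the $P(L)^{n_L}$ for these $L$. The functor $X\mapsto M^+X$ is exact. By (b), it takes low modules to low modules. Moreover $M^+\Sti_x=M\Sti_x$.

The remaining $P(L)$ with $n_L\neq0$ kill all low modules. So the first equation of (\ref{test}) and Lemma \ref{summands} give
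$$[T'_x]=\sum_\la\la\,[M^+T_x^\la]+\sum_Un_{L(U)}[P(U)].$$
If $n_{L(U)}\neq0$, then $L(U)$ is not in a low row, so $U$ is not low.

Put $B=k[N'_x/Q]$, and let $j\in B$ be an idempotent which kills exactly the low simple modules. Multiplying by $j$, we get an identity between classes of $jBj$-modules:
$$[j\Sti'_x]=[j(M\Sti_x)]+\sum_Un_{L(U)}[jP(U)].\leqno{(*)}$$
The $jP(U)$ which occur are pairwise non-isomorphic indecomposable projective $jBj$-modules. By Lemma \ref{summands}, $M\Sti_x$ has no projective summand, so it is killed by $\mathrm{soc}(B)$. Since $B$ is symmetric, $\mathrm{soc}(jBj)=j\,\mathrm{soc}(B)j$. So $j(M\Sti_x)$ has no projective summand either.

By the Krull-Schmidt theorem, $(*)$ now shows that every $n_{L(U)}$ is in $\NM$. It also shows that $\g_Q[\Sti_x]$ is the class of a module $X$ with $jX\simeq j\Sti'_x$. The same argument, starting from the second equation of (\ref{test}), applies to row $x$ and to $\g_Q^*[\Sti'_x]$. This proves (a).

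As a $kH'$-module, $X$ has the composition factor $S'_x$ once, and its other factors are low. For low $y$, adjunction and the induction hypothesis give
$$\dim\Hom_{H'}(X,S'_y)=\dim\Hom_H(S_x,S_y)=0.$$
The adjunction is two-sided, so $\Hom_{H'}(S'_y,X)=0$ as well. Hence the head and the socle of $X$ are both $S'_x$, and $X\simeq S'_x$. The other half of (b) is proved in the same way.

Finally, every $L$ with $n_L\neq0$ lies in some column, because $\Br_Q(b)$ acts as the identity on the constituents of $\g_Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
We show, by descending induction on $|Q|$, that the constituents of $\g b$ with vertex $\delta Q$ have coefficients in $\NM$.

By \cite{Br1}, the Brauer quotient at $\delta Q$ gives a bijection between the indecomposable $\ell$-permutation modules with vertex $\delta Q$ and the modules $P(L)$. It takes those with a larger vertex to modules without projective summands, and it kills all the others. So the induction hypothesis shows that Proposition \ref{stripping} applies, and the $n_L$ are the coefficients in question.

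Thus $\g b=[M]$ for a bimodule $M$ which is projective on both sides. It induces a bijection $\Irr b\to\Irr b'$, so it induces a Morita equivalence \cite[Th\'eor\`eme 0.2]{Br2}. The last assertion is Proposition \ref{stripping} (b) for $Q=1$.
\end{proof}

\section{Iterated Howe lifts}

We return to the notation of \S\ref{setup}. By (\ref{orders}), the action of $C$ on $G$ is admissible. The aim of this section is the following result.

\begin{theo}\label{existence}
For every $\ell$-subgroup $Q$ of $G'$, the pair $(b,Q)$ has a triangular system.
\end{theo}

\subsection{The trace of $c$ on a Weil lattice}

\begin{lem}\label{weil trace}
Let $\WM$ be a symplectic $\FM_q$-space. Let $\omega$ be a Weil lattice of $\WM\otimes\FM_{q^u}$, viewed as an $\FM_q$-space through the trace, so that $C$ acts on $\omega$. Then, on any subgroup of $\Sp(\WM)$ of order prime to $u$, $\tau(\omega)$ is the class of a Weil lattice of $\WM$.
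\end{lem}

\begin{proof}
The order of $q$ modulo $u$ is odd, so no non-trivial simple $\FM_qC$-module is self-dual. Hence, for the trace form, $\FM_{q^u}=\FM_q\perp(L\oplus L^*)$, where $L$ and $L^*$ are isotropic and $C$-stable, and $L^C=0$. By (W1) and (W2),
$$\omega\simeq\omega_\WM\otimes\OC[\WM\otimes L]$$
as modules for $\Sp(\WM)\times C$. There is no twist, because $\Sp(\WM)$ has determinant $1$ and $C$ has odd order. The only point of $\WM\otimes L$ fixed by $C$ is $0$, and we conclude by (\ref{permutation}).
\end{proof}

\subsection{Chains}\label{chains}
Let $R$ be a semisimple $\FM_q$-algebra with an involution. A {\it chain} over $R$ is a sequence $V_0,V_1,\dots,V_t=0$ of $R$-modules of dimension at most $n$, with non-degenerate $\FM_q$-bilinear forms $\langle\,,\rangle_i$. We require that the forms be alternately symmetric and alternating, and that adjunction induce the involution of $R$.

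Let $H'_i$ be the group of $R$-linear isometries of $V_i$, and let $\hG'_i$ be the space of skew $R$-linear endomorphisms. For $x\in\WM_i=\Hom_R(V_{i-1},V_i)$, define $x^*$ by $\langle xv,w\rangle_i=\langle v,x^*w\rangle_{i-1}$. Then $x^*x\in\hG'_{i-1}$ and $xx^*\in\hG'_i$, and $(x,y)=\Tr(x^*y)$ is a symplectic form on $\WM_i$. The pair $(H'_{i-1},H'_i)$ is a product of dual pairs over extensions of $\FM_q$. We write $H_i$ and $\hG_i$ for the same objects over $\FM_{q^u}$, and we put $\WM=\bigoplus\WM_i$.

\medskip

The main example is the following. Let $R$ be generated by $E$ and $Q$ in $\End(V)$, let $V_0=V$, and let $e\in\hG'_0$ be nilpotent. The {\it chain of $e$} is given by
$$V_i=e^iV,\qquad\langle ev,w\rangle_i=\langle v,w\rangle_{i-1}\quad(v\in V_{i-1},\ w\in V_i).$$
Let $D$ be the stabilizer of $e$ in $N'$. It acts on all the $V_i$ by similitudes with a common multiplier, and it normalizes $R$. So it acts symplectically on $\WM$. Its subgroup $Q$ acts trivially on $\WM$. For chains which are not given in this way, we put $D=1$.

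\medskip

Let $\hat N=(H_0\times\dots\times H_t)\,D\subset\prod\GL(V_i\otimes\FM_{q^u})$. Its quotient by $H_1\times\dots\times H_t$ is the group $H_0D$ acting on $V_0\otimes\FM_{q^u}$. Let $\e$ be a linear character of $\hat N\rtimes C$ which is trivial on $C$, and on $Q$ in the main example. With $\omega$ as in Lemma \ref{weil trace}, put
$$T=k\otimes(\e\otimes\omega)^{H_1\times\dots\times H_t}\qquad\text{and}\qquad
T'=k\otimes(\e\otimes\omega_\WM)^{H'_1\times\dots\times H'_t}.$$
These are modules for $H_0D\rtimes C$ and for $H'_0D$. In the main example, $Q$ acts trivially on them.

By (\ref{orders}), the action of $C$ on $\hat N$ is admissible. So Lemma \ref{weil trace} and Corollary \ref{invariants} give
\begin{equation}\label{descent}
\tau(T)=[T'].
\end{equation}
As a $kH_0$-module, $T$ is the reduction of the character obtained from the trivial character of $H_t=1$ by $t$ successive Howe lifts. The same holds for $T'$.

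\subsection{The case where $\ell$ is odd}

\begin{lem}\label{brauer unipotent}
$\Br_Q(b)$ is the sum of the unipotent blocks of $H=C_G(Q)$.
\end{lem}

\begin{proof}
We argue by induction on $n$, and we may assume that $Q\neq1$. Let $z\in Z(Q)$ have order $\ell$. Then $C_G(z)=I\times L$, where $I$ is the isometry group of the fixed space of $z$, and $L$ is a product of linear and unitary groups. By \cite[Th\'eor\`eme 3.2]{BrMi}, $\Br_{\langle z\rangle}(b)$ is the sum of the unipotent blocks of $I\times L$.

Each factor of $L$, and each factor of $C_L(Q)$, has a centre of order divisible by $\ell$. So its only unipotent block is the principal block. Now apply the induction hypothesis to $I$, and Brauer's third main theorem to $L$.
\end{proof}

Let $\XC$ be the set of unipotent characters of $H'$. We identify it with that of $H$ by means of the labels. Let $h$ be the sum of the functions of \S\ref{odd facts} on the factors of $H$. Theorem \ref{unitriangular} provides the modules $S_x$ and $S'_x$.

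For a unipotent character $\chi$ of one factor, apply Theorem \ref{howe} repeatedly until the trivial group is reached. The iterated Howe lift along this sequence of dual pairs has the form
\begin{equation}\label{leading}
\chi+\sum_{\varphi\prec\chi}m_\varphi\,\varphi.
\end{equation}
Indeed, suppose that this holds for $\chi^\flat$. By Theorem \ref{howe} (a), the lift of any $\rho\prec\chi^\flat$ has only constituents $\varphi\prec\chi$. By (a) and (b), $\Theta(\chi^\flat)$ has the form (\ref{leading}).

By (\ref{monotone}) and Theorem \ref{unitriangular}, the reduction of a product of characters (\ref{leading}) satisfies (T2). In view of (\ref{descent}), it remains to realize these products as in \S\ref{chains}, with an action of the whole of $N_x$.

If $E=\FM_q$, then $N'$ is the direct product of $I(V^Q)$ and of the normalizer of $Q$ in $I([V,Q])$, and likewise for $N$. We may treat the two factors separately and take the tensor product. For $I(V^Q)$, we use the chain over $\FM_q$ and the character $\e$ given by Theorem \ref{howe}. The same choices work over $\FM_{q^u}$, since $q^u\equiv q\bmod4$.

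So we may assume that $E\neq\FM_q$ or $V^Q=0$. As $Q$ has odd order, it has no non-trivial real irreducible character. Hence all factors of $H$ are linear or unitary. A label $x$ is a family of partitions, one for each factor. Let $e\in\hG'_0$ be a nilpotent element whose Jordan types are the transposed partitions. The chain of $e$ gives exactly the required dual pairs. Nilpotent classes of $H'$ are determined by their Jordan types, so $N'_x=H'D$ and $N_x=HD$.

Finally we need a character $\e$ which restricts to the product of the characters $\nu$. The centre $Z$ of $R$ acts on $\WM_i$. Its centralizer in $\Sp(\WM_i)$ is a product of linear and unitary groups, and $\hat N'$ acts through its normalizer. This normalizer is a product of wreath products of semilinear groups. Each semilinear group is generated by the linear or unitary group, a field automorphism and, in the linear case, a duality commuting with that automorphism. So it is abelian modulo the kernel of $\nu$, and $\nu$ extends to it.

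Therefore the product of the characters $\nu$ extends to the normalizer. Multiplying over $i$, we get a character of $\hat N'$ which is trivial on $Q$. Since $u$ is odd, the character $\nu$ over $\FM_{q^u}$ restricts to the character $\nu$ over $\FM_q$. So these characters glue to the required character of $\hat N=(\prod H_i)\hat N'$. This proves Theorem \ref{existence} for odd $\ell$.

\subsection{Generalized Gelfand-Graev characters}
Let $\ell=2$, so that $p>3n$. We now use only the chains of nilpotent elements, with $\e=1$. The results of this subsection involve a single field, which may be $\FM_q$ or $\FM_{q^u}$, and we omit the primes.

For a nilpotent $e\in\hG_0$, put $h(e)=(\rk e,\rk e^2,\dots)$. We order these sequences lexicographically. Let $\theta_i$ be the iterated Howe lift to $H_i$ along the chain of $e$, and put $\theta_e=\theta_0$.

For a nilpotent $f\in\hG_0$, choose an $\mathfrak{sl}_2$-triple. It gives a grading $\hG_0=\bigoplus\hG_0(j)$ with $f\in\hG_0(2)$. The generalized Gelfand-Graev character $\G_f$ is induced from a $p$-subgroup, so it is projective. It satisfies
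$$\langle\theta,\G_f\rangle=|\hG_0(1)|^{-1/2}\,|\hG_0(\le-2)|^{-1}\sum_{X\in\hG_0(\le-2)}\psi(\Tr fX)\,\theta(\exp X)$$
for all class functions $\theta$ (see \cite[\S 2]{Lu}).

Put $\Sigma=f+\hG_0(\le1)$. If $z\in\Sigma$, then $\rk z^j\ge\rk f^j$ for all $j$. The group $U=\exp\hG_0(\le-1)$ acts freely on $\Sigma$, with the Slodowy slice as a section \cite[Lemma 2.1]{GG}. It follows that the $z\in\Sigma$ with $\rk z^j=\rk f^j$ for all $j$ are exactly the $U$-conjugates of $f$.

\begin{prop}\label{whittaker}
If $h(f)\ge h(e)$, then $\langle\theta_e,\G_f\rangle$ is $1$ if $e$ and $f$ are $H_0$-conjugate, and $0$ otherwise.
\end{prop}

\begin{proof}
For a function $\mu$ on $\hG_i$, put $\hat\mu(X)=\sum_z\mu(z)\psi(\Tr zX)$. Call $\mu$ {\it unipotent} if $\hat\mu$ vanishes on non-nilpotent elements. In that case put
$$\mu[\theta]=\sum_X\hat\mu(X)\,\theta(\exp X).$$
Let $\mu_0$ be equal to $|\hG_0(1)|^{-1/2}|\hG_0|^{-1}$ on $\Sigma$, and to $0$ elsewhere. It is unipotent, and $\mu_0[\theta_0]=\langle\theta_e,\G_f\rangle$. Define $\mu_i$ on $\hG_i$ by
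$$\mu_i(y)=\frac{|\hG_{i-1}|}{|H_i|\,|\WM_i|^{1/2}}\sum_{x\in\WM_i,\ xx^*=y}\mu_{i-1}(x^*x).$$

\medskip

\noindent{\it Step 1. If $\mu_{i-1}$ is unipotent and supported on elements of rank at least $\dim V_i$, then $\mu_i$ is unipotent and $\mu_{i-1}[\theta_{i-1}]=\mu_i[\theta_i]$.}

Let $g\in H_i$. Let $V^1\subset V_i$ be its generalized $1$-eigenspace, on which it acts as $\exp Y$. Apply (W4) to $\Hom_R(V_{i-1},V^1)$, and (W3) to its orthogonal complement. For nilpotent $X\in\hG_{i-1}$, we get
$$\omega_{\WM_i}(\exp X,g)=\kappa(g)\sum_{x\in\Hom_R(V_{i-1},V^1)}\psi(\Tr xx^*Y-\Tr x^*xX),$$
where $\kappa(g)$ does not depend on $X$. If $V^1=V_i$, then $\kappa(g)=|\WM_i|^{-1/2}$. By Fourier inversion,
$$\sum_X\hat\mu_{i-1}(X)\,\omega_{\WM_i}(\exp X,g)=\kappa(g)\,|\hG_{i-1}|\sum_{x\in\Hom_R(V_{i-1},V^1)}\mu_{i-1}(x^*x)\,\psi(\Tr xx^*Y).$$
If $V^1\neq V_i$, this vanishes, because $\rk x^*x<\dim V_i$. If $V^1=V_i$, it equals $|H_i|\,\hat\mu_i(Y)$.

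It remains to show that $\hat\mu_i(Y)=0$ if $Y$ is not nilpotent. Up to a constant,
$$\hat\mu_i(Y)=\sum_X\hat\mu_{i-1}(X)\sum_{x\in\WM_i}\psi(\Tr xx^*Y-\Tr x^*xX).$$
The inner sum factorizes along the Fitting decomposition of $Y$. The factor on which $Y$ is invertible is a non-degenerate Gauss sum, whose discriminant does not depend on the nilpotent element $X$. The other factor involves only maps $x$ of rank less than $\dim V_i$. So the total vanishes, as above.

\medskip

\noindent{\it Step 2. Iteration.}

If $\rk x^*x\ge\dim V_i$, then $x$ is surjective, and $x^*$ identifies $(V_i,xx^*)$ with the restriction of $x^*x$ to its image. Suppose that $\rk f^j=\dim V_j$ for all $j<i$. By induction, every element in the support of $\mu_{i-1}$ is then similar to the restriction of some $z\in\Sigma$ to $z^{i-1}V$. So it has rank at least $\rk f^i$, and $\rk f^i\ge\dim V_i$ because $h(f)\ge h(e)$. Hence Step 1 applies.

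If $\rk f^i>\dim V_i$, then $\mu_i=0$. This settles the case $h(f)>h(e)$. If $h(f)=h(e)$, we reach $V_t=0$ and obtain
$$\langle\theta_e,\G_f\rangle=|\hG_0(1)|^{-1/2}\prod_{i=1}^t\frac{|\hG_i|}{|H_i|\,|\WM_i|^{1/2}}\cdot|\{x\in\ZC\mid x_1^*x_1\in\Sigma\}|.\leqno{(*)}$$
Here $\ZC$ is the set of sequences of surjections $x_i\in\WM_i$ such that $x_ix_i^*=x_{i+1}^*x_{i+1}$ for $1\le i<t$.

\medskip

\noindent{\it Step 3. Counting.}

The maps $e:V_{i-1}\to V_i$ form a point of $\ZC$. A surjection $x_i$ is determined by $x_i^*x_i$ up to a unique element of $H_i$. By Witt's theorem, it is determined by $x_ix_i^*$ up to $H_{i-1}$. So $x\mapsto x_1^*x_1$ makes $\ZC$ a principal $(H_1\times\dots\times H_t)$-bundle over the class of $e$.

Since $h(f)=h(e)$, the class of $e$ meets $\Sigma$ only if it contains $f$. In that case it meets $\Sigma$ in $|U|$ points, and $(*)$ becomes
$$|U|\,|\hG_0(1)|^{-1/2}\prod_{i=1}^t|\hG_i|\,|\WM_i|^{-1/2}.$$

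Let $o$ be the dimension of the geometric class of $e$. Then $o=2\dim\hG_0(\le-1)-\dim\hG_0(1)$. On the other hand, the description of $\ZC$ as a principal bundle also holds over the algebraic closure. The equations defining $\ZC$ are the moment map of the free action of $H_1\times\dots\times H_t$, so they are submersive. Hence $o=\sum_{i\ge1}(\dim\WM_i-2\dim\hG_i)$. Comparing the two expressions for $o$, we see that the product above equals $1$.
\end{proof}

\begin{coro}\label{simples two}
There is a bijection $e\mapsto S_e$ between the nilpotent classes of $\hG_0$ and the simple modules in the principal block of $kH_0$, with the following property. The reduction of $\theta_e$ contains $S_e$ once, and otherwise only factors $S_f$ with $h(f)<h(e)$.
\end{coro}

\begin{proof}
Since $\G_e$ is projective and $\langle\theta_e,\G_e\rangle=1$, exactly one composition factor $S_e$ of $\theta_e$ pairs non-trivially with $\G_e$, and it occurs once. If $f$ is not conjugate to $e$ and $h(f)\ge h(e)$, then $S_f$ does not occur in $\theta_e$, by Proposition \ref{whittaker}. In particular the $S_e$ are pairwise distinct.

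By (E2), all composition factors of $\theta_e$ lie in the principal block. By (E1), the $S_e$ exhaust the simple modules of this block.
\end{proof}

\subsection{The case $\ell=2$}
By Brauer's third main theorem, $\Br_Q(b)$ is the principal block of $H=C_G(Q)$. The group $H_0$ is normal in $H$, the quotient is a $2$-group, and $H=H_0H'$.

The groups $H'_0$ and $H_0$ have factors of the same types, so they have the same number of nilpotent classes. By coprime action, distinct nilpotent classes of $H'_0$ remain distinct under $H_0$. So the two sets of classes are identified. By Corollary \ref{simples two}, they label the simple modules $S'_e$ and $S_e$ of the principal blocks. These labellings are $N'$-equivariant, because the construction of $\theta_e$ is.

Let $\XC$ be the set of $H'$-orbits of nilpotent elements of $\hG'_0$, with the function $h$ above. Let $e$ represent $x\in\XC$. Since $H/H_0$ is a $2$-group, $S_e$ extends uniquely to its stabilizer $H_0(D\cap H)$ in $H$. The extension induces to a simple module $S_x$, and this gives each simple module of the principal block of $H$ once. Define $S'_x$ in the same way.

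We have $N_x=HD$. With $T$ and $T'$ attached to the chain of $e$, put
$$T_x=\Ind_{H_0D}^{HD}T\qquad\text{and}\qquad T'_x=\Ind_{H'_0D}^{H'D}T'.$$
Both inductions can be computed with the same coset representatives, taken in $H'$. So (T1) follows from (\ref{descent}), and (T2) follows from Corollary \ref{simples two}. This completes the proof of Theorem \ref{existence}.

\section{Independence of $q$}

\subsection{Proof of Theorem B}
By Theorems \ref{criterion} and \ref{existence}, $\g b=[M]$ for a splendid Morita bimodule $M$. It sends the simple modules of $b$ onto the simple modules of the unipotent blocks of $G'$. This proves Theorem B for the groups $G$ of \S\ref{setup}.

Up to a central direct factor of odd order, which acts trivially on the unipotent blocks, each remaining group is a normal subgroup $G_1$ of such a group $G$. Here either $\ell=2$ and $G/G_1$ is a $2$-group, or $\ell$ is odd and $[G:G_1]=2$. In both cases $b\in\OC G_1$.

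Let $\Delta=G'\times_{G/G_1}G$, so that $\OC G=\Ind_\Delta^{G'\times G}\OC G_1$. We claim that $M$ is induced from an $\ell$-permutation $\OC\Delta$-module $M_1$. If $\ell=2$, this follows from Green's indecomposability theorem. If $\ell$ is odd, it holds because $s_G\in\OC G_1$, so that $\g b$ is invariant under twisting by the non-trivial character of $(G'\times G)/\Delta$.

Thus $M$ is a $G/G_1$-graded Morita bimodule between crossed products. Taking the components of degree $1$ of its endomorphism algebras on both sides, we see that $M_1$ induces a Morita equivalence between the unipotent blocks of $G_1$ and $G'_1$. \qed

\bigskip

\noindent{\sc Remark - } Central $\ell$-elements of $G$ act in the same way on both sides of $M$, because its indecomposable summands are summands of $\OC G$. So the equivalences pass to central quotients.

\subsection{Local constancy}
Let $\Gb$ have connected centre, with Weyl group $W$, cocharacter lattice $Y$ and diagram automorphism $\sigma$. Let $R$ now be the completion of $\ZM_\ell[Y]$ at its augmentation ideal. Let $\SC$ be the category of Soergel bimodules, generated by the $R\otimes_{R^s}R$ for the simple reflections $s$. Let $P$ be a $\sigma$-stable direct sum of Bott-Samelson bimodules which generates $\SC$ additively.

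For $t\in\ZM_\ell^\times$, the automorphism $t\sigma$ of $Y\otimes\ZM_\ell$ induces a monoidal autoequivalence $F_t$ of $\SC$. Put
$$\EC_t=\int^{Z\in\SC}\Hom_\SC(Z\otimes P,\,P\otimes F_tZ).$$
This is an algebra over $R^W$, whose product is induced by the tensor product in the variable $Z$.

\begin{theo}[Eteve, Zhu]\label{trace theorem}
The sum of the unipotent blocks of $\ZM_\ell\Gb(q)$ is Morita equivalent to $\EC_q$.
\end{theo}

Indeed, its derived category is the categorical trace of Frobenius on the Hecke category \cite{Et1}, \cite{Zh}. The image of $P$ is a projective generator \cite{Et2}, and $\EC_q$ is its endomorphism algebra. See \cite[\S 1.1]{Et3} for the formulation in terms of Soergel bimodules, which uses \cite{BeRi}. Another convention for the trace replaces $F_t$ by its inverse, which makes no difference below.

The next statement is the integral form of the local constancy theorem of \cite{Et3}.

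\begin{coro}\label{constancy}
For each $q$ there is an $m$ such that $\BC(\Gb(q))$ and $\BC(\Gb(q_1))$ are Morita equivalent for all prime powers $q_1\equiv q\bmod\ell^m$.
\end{coro}

\begin{proof}
By Higman's theorem \cite{Hi}, there is an $a$ such that the order $\EC_q$ is determined up to isomorphism by $\EC_q/\ell^a\EC_q$. Let $\mG$ be the augmentation ideal of $R^W$. Choose $j$ such that $\mG^j\EC_q\subset\ell^a\EC_q$, and put $J=(\ell^a,\mG^{j+1})$.

The algebra $\EC_t/J\EC_t$ depends only on the action of $F_t$ on finitely many morphism spaces of $\SC/J$. These are finite, and $\ZM_\ell^\times$ acts continuously on them. So $\EC_{q_1}/J\EC_{q_1}\simeq\EC_q/J\EC_q$ as $R^W$-algebras when $q_1$ is close to $q$.

This algebra is killed by $\mG^j$. By Nakayama's lemma, $\mG^j\EC_{q_1}\subset\ell^a\EC_{q_1}$. Hence $\EC_{q_1}/\ell^a\EC_{q_1}\simeq\EC_q/\ell^a\EC_q$.
\end{proof}

\subsection{Proof of Theorem A}
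Let $\Gb$ be as in Theorem A, and let $n$ be as in Theorem B for the corresponding classical group. We first check that
\begin{equation}\label{step}
\BC(\Gb(p))\text{ and }\BC(\Gb(p^u))\text{ are Morita equivalent}
\end{equation}
whenever $p>3n$ and $u$ are primes satisfying the hypotheses of Theorem B with $q=p$.

In types $A$ and ${}^2\!A$, or if $\ell=2$, this follows from Theorem B and the remark after its proof. Let $\ell$ be odd. In the other types, the unipotent blocks do not depend on the isogeny type \cite[Theorem 17.7]{CE}, so Theorem B covers types $C$, $D$ and ${}^2\!D$. Finally, $\EC_t$ depends only on $Y\otimes\ZM_\ell$ with the action of $\sigma$ and of the simple reflections. These data are the same in types $B$ and $C$, so Theorem \ref{trace theorem} reduces type $B$ to type $C$.

Now let $q$ and $q'$ generate the same closed subgroup of $\ZM_\ell^\times$. Choose $m\ge1$ as in Corollary \ref{constancy} for both $q$ and $q'$. There is an integer $u_0$, prime to $\ell(\ell-1)$, such that $q^{u_0}\equiv q'\bmod\ell^m$. Let $r>n+\ell$ be a prime. By Dirichlet's theorem, there is a prime $u$ with
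$$u\equiv u_0\bmod\ell^m(\ell-1)\qquad\text{and}\qquad u\equiv1\bmod r.$$
There is then a prime $p>3n$ which is congruent to $q$ modulo $\ell^m$ and has order $r$ modulo $u$.

The pair $(p,u)$ satisfies the hypotheses of Theorem B, and $p^u\equiv q'\bmod\ell^m$. By Corollary \ref{constancy} and (\ref{step}), the algebras
$$\BC(\Gb(q)),\qquad\BC(\Gb(p)),\qquad\BC(\Gb(p^u)),\qquad\BC(\Gb(q'))$$
are all Morita equivalent. \qed

\begin{thebibliography}{BMO}

\bibitem[AMR]{AMR} {\sc A.-M. Aubert, J. Michel \& R. Rouquier}, Correspondance de Howe pour les groupes r\'eductifs sur les corps finis, {\it Duke Math. J.} {\bf 83} (1996).

\bibitem[BeRi]{BeRi} {\sc R. Bezrukavnikov \& S. Riche}, A topological approach to Soergel theory, in {\it Representation theory and algebraic geometry}, Birkh\"auser, 2022.

\bibitem[BK]{BK} {\sc C. Bonnaf\'e \& R. Kessar}, On the endomorphism algebras of modular Gelfand-Graev representations, {\it J. Algebra} {\bf 320} (2008).

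\bibitem[BMO]{BMO} {\sc C. Broto, J. M\o ller \& B. Oliver}, Equivalences between fusion systems of finite groups of Lie type, {\it J. Amer. Math. Soc.} {\bf 25} (2012).

\bibitem[Br1]{Br1} {\sc M. Brou\'e}, On Scott modules and $p$-permutation modules: an approach through the Brauer morphism, {\it Proc. Amer. Math. Soc.} {\bf 93} (1985).

\bibitem[Br2]{Br2} {\sc M. Brou\'e}, Isom\'etries de caract\`eres et \'equivalences de Morita ou d\'eriv\'ees, {\it Publ. Math. IH\'ES} {\bf 71} (1990).

\bibitem[BrMi]{BrMi} {\sc M. Brou\'e \& J. Michel}, Blocs et s\'eries de Lusztig dans un groupe r\'eductif fini, {\it J. reine angew. Math.} {\bf 395} (1989).

\bibitem[BDT]{BDT} {\sc O. Brunat, O. Dudas \& J. Taylor}, Unitriangular shape of decomposition matrices of unipotent blocks, {\it Ann. of Math.} {\bf 192} (2020).

\bibitem[BrKl]{BrKl} {\sc J. Brundan \& A. Kleshchev}, Blocks of cyclotomic Hecke algebras and Khovanov-Lauda algebras, {\it Invent. Math.} {\bf 178} (2009).

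\bibitem[CE]{CE} {\sc M. Cabanes \& M. Enguehard}, {\it Representation theory of finite reductive groups}, Cambridge University Press, 2004.

\bibitem[Ch]{Ch} {\sc R. Chaneb}, Basic sets for unipotent blocks of finite reductive groups in bad characteristic, {\it Int. Math. Res. Not.} (2021).

\bibitem[Di]{Di} {\sc R. Dipper}, On the decomposition numbers of the finite general linear groups II, {\it Trans. Amer. Math. Soc.} {\bf 292} (1985).

\bibitem[Et1]{Et1} {\sc A. Eteve}, Free monodromic Hecke categories and their categorical traces, arXiv:2412.13323.

\bibitem[Et2]{Et2} {\sc A. Eteve}, Tilting representations of finite groups of Lie type, arXiv:2412.13326.

\bibitem[Et3]{Et3} {\sc A. Eteve}, Generic unipotent representations of finite reductive groups, arXiv:2611.16014.

\bibitem[GG]{GG} {\sc W. L. Gan \& V. Ginzburg}, Quantization of Slodowy slices, {\it Int. Math. Res. Not.} (2002).

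\bibitem[Ge]{Ge} {\sc M. Geck}, On the decomposition numbers of the finite unitary groups in non-defining characteristic, {\it Math. Z.} {\bf 207} (1991).

\bibitem[GI]{GI} {\sc M. Geck \& L. Iancu}, Ordering Lusztig's families in type $B_n$, {\it J. Algebraic Combin.} {\bf 38} (2013).

\bibitem[GM]{GM} {\sc M. Geck \& G. Malle}, Cuspidal unipotent classes and cuspidal Brauer characters, {\it J. London Math. Soc.} {\bf 53} (1996).

\bibitem[G\'er]{Ger} {\sc P. G\'erardin}, Weil representations associated to finite fields, {\it J. Algebra} {\bf 46} (1977).

\bibitem[GZ]{GZ} {\sc R. Gomez \& C.-B. Zhu}, Local theta lifting of generalized Whittaker models associated to nilpotent orbits, {\it Geom. Funct. Anal.} {\bf 24} (2014).

\bibitem[GH]{GH} {\sc S. Gurevich \& R. Howe}, Rank and duality in representation theory, {\it Jpn. J. Math.} {\bf 15} (2020).

\bibitem[Hi]{Hi} {\sc D. G. Higman}, On isomorphisms of orders, {\it Michigan Math. J.} {\bf 6} (1959).

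\bibitem[Is]{Is} {\sc I. M. Isaacs}, {\it Character theory of finite groups}, Academic Press, 1976.

\bibitem[Ke]{Ke} {\sc R. Kessar}, Shintani descent and perfect isometries for blocks of finite general linear groups, {\it J. Algebra} {\bf 276} (2004).

\bibitem[KK]{KK} {\sc S. Koshitani \& N. Kunugi}, The principal $3$-blocks of the $3$-dimensional projective special unitary groups in non-defining characteristic, {\it J. reine angew. Math.} {\bf 539} (2001).

\bibitem[KP]{KP} {\sc H. Kraft \& C. Procesi}, On the geometry of conjugacy classes in classical groups, {\it Comment. Math. Helv.} {\bf 57} (1982).

\bibitem[Ku]{Ku} {\sc N. Kunugi}, Morita equivalent $3$-blocks of the $3$-dimensional projective special linear groups, {\it Proc. London Math. Soc.} {\bf 80} (2000).

\bibitem[LS]{LS} {\sc T.-J. Li \& J. Shotton}, On endomorphism algebras of Gelfand-Graev representations II, {\it Bull. London Math. Soc.} {\bf 55} (2023).

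\bibitem[Li]{Li} {\sc M. Linckelmann}, Stable equivalences of Morita type for self-injective algebras and $p$-groups, {\it Math. Z.} {\bf 223} (1996).

\bibitem[Lu]{Lu} {\sc G. Lusztig}, A unipotent support for irreducible representations, {\it Adv. Math.} {\bf 94} (1992).

\bibitem[Pa1]{Pa1} {\sc S.-Y. Pan}, Howe correspondence of unipotent characters for a finite symplectic/even-orthogonal dual pair, {\it Amer. J. Math.} {\bf 146} (2024).

\bibitem[Pa2]{Pa2} {\sc S.-Y. Pan}, Lusztig correspondence and Howe correspondence for finite reductive dual pairs, {\it Math. Ann.} {\bf 390} (2024).

\bibitem[Pu]{Pu} {\sc L. Puig}, Alg\`ebres de source de certains blocs des groupes de Chevalley, {\it Ast\'erisque} {\bf 181--182} (1990).

\bibitem[Ro]{Ro} {\sc R. Rouquier}, Modular representations of finite groups and Lie theory, {\it J. Algebra} {\bf 656} (2024).

\bibitem[Th]{Th} {\sc T. Thomas}, The character of the Weil representation, {\it J. London Math. Soc.} {\bf 77} (2008).

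\bibitem[Wa]{Wa} {\sc A. Watanabe}, The Glauberman character correspondence and perfect isometries for blocks of finite groups, {\it J. Algebra} {\bf 216} (1999).

\bibitem[Zh]{Zh} {\sc X. Zhu}, Tame categorical local Langlands correspondence, arXiv:2504.07482.

\end{thebibliography}

\end{document}
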